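\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Sharp integral curvature estimates for gradient shrinking Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal growth of curvature integrals on complete gradient
shrinking Ricci solitons, with no assumption on the curvature. The exponential
weight in the known $L^{2}$ estimates is replaced by the critical polynomial
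weight. For $1\leq q<2$ the integral of $|Rm|^{q}$ over a ball of radius $r$ is
shown to be at most $Cr^{n-2}$. Both rates are attained by
$\Sp^{2}\times\R^{n-2}$. A gap theorem for the volume growth follows.
\end{abstract}

\maketitle

\section{Introduction and the results}

A gradient shrinking Ricci soliton, or shrinker, is a complete Riemannian
manifold $(M^{n},g)$ with a function $f$ such that
\begin{equation*}
Ric+Hess(f)=\tfrac12 g,\qquad R+|\nabla f|^{2}=f.
\end{equation*}
Here $R$ is the scalar curvature and the second identity is a normalization.
Shrinkers are classified in dimensions two and three, so we take $n\geq4$. It
is known that $R\geq0$ (\cite{Ch}), that $f$ has a minimum point $p$, and that
$1+f$ is comparable to $(1+d(p,\cdot))^{2}$ with dimensional constants
(\cite{CZ,HM}). The entropy $\mu=\log\int_{M}(4\pi)^{-n/2}e^{-f}$ is always
finite. We fix $A$ with $\mu\geq-A$, and we write $C,c$ for positive constants
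depending only on $n$ and $A$. We use the norm $|Rm|^{2}=\sum R_{ijkl}^{2}$,
so that $|Rm|=R=1$ on $\Sp^{2}\times\R^{n-2}$.

No pointwise bound for the curvature tensor of a general shrinker is known, and
integral bounds take its place in many arguments. Munteanu and Sesum
(\cite{MS}) proved that
\begin{equation}
\int_{M}|Ric|^{2}e^{-\lambda f}<\infty\quad\text{for all }\lambda>0,
\label{MS}
\end{equation}
and applied this to shrinkers with harmonic Weyl tensor. Li and Wang
(\cite{LW1}) extended (\ref{MS}) to the full curvature tensor, using the
$L^{2}$ estimate of Jiang and Naber (\cite{JN}). In \cite{LW2} they carried
Bamler's theory (\cite{B1,B2,B3}) over to shrinkers and obtained
\begin{equation}
\int_{B_{p}(r)}|Rm|^{2-\eps}\leq C(n,A,\eps)\,r^{n-2+2\eps}.
\label{LW}
\end{equation}
Compared with the cylinder $\Sp^{2}\times\R^{n-2}$, this estimate has a loss in
the power of $r$, and it does not reach the exponent $2$. Our main result gives
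the optimal weight in (\ref{MS}).

\begin{thm}
\label{main} Every complete gradient shrinking Ricci soliton satisfies
\begin{equation*}
\int_{B_{p}(r)}|Rm|^{2}(1+f)^{1-\frac n2}\leq C\log r\quad\text{for all }r\geq2.
\end{equation*}
Consequently, for a nonincreasing function $\omega:[0,\infty)\to[0,\infty)$,
the integral $\int_{M}|Rm|^{2}(1+f)^{1-\frac n2}\omega(f)$ is finite on all
$n$-dimensional shrinkers if and only if
$\int_{1}^{\infty}\omega(s)\frac{ds}{s}<\infty$. The same statements hold for
$Ric$.
\end{thm}

We also remove the loss in (\ref{LW}).

\begin{thm}
\label{Lq} For $r\geq1$, $1\leq q<2$ and $\lambda>0$, every complete gradient
shrinking Ricci soliton satisfies
\begin{equation*}
\int_{B_{p}(r)}|Rm|^{q}\leq\frac{C}{2-q}\,r^{n-2},\qquad
Vol\big(B_{p}(r)\cap\{|Rm|\geq\lambda\}\big)\leq\frac{C}{\lambda^{2}}\,r^{n-2}.
\end{equation*}
\end{thm}

The next result shows that the logarithm in Theorem \ref{main} comes only from
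the region where the scalar curvature dominates.

\begin{thm}
\label{L2} Every complete gradient shrinking Ricci soliton satisfies
\begin{equation*}
\int_{\{|Rm|\geq2R\}}|Rm|^{2}(1+f)^{1-\frac n2}\leq C
\end{equation*}
and, for $r\geq1$,
\begin{equation}
\int_{B_{p}(r)}|Rm|^{2}\leq Cr^{n-2}\log\Big(2+\sup_{B_{p}(r)}R\Big).
\label{single}
\end{equation}
If the soliton is K\"ahler, then $\int_{B_{p}(r)}|Rm|^{2}\leq Cr^{n-2}$.
\end{thm}

Thus the optimal rate $\int_{B_{p}(r)}|Rm|^{2}=O(r^{n-2})$ holds if $M$ is
K\"ahler or has bounded scalar curvature. On an arbitrary shrinker it holds on
average over dyadic radii, by Theorem \ref{main}, and up to a factor $\log r$
at each radius, since $R\leq f$. We have not been able to remove this factor at
each radius in general. By Theorem \ref{L2}, doing so is equivalent to proving
$\int_{B_{p}(r)}R^{2}=O(r^{n-2})$.

The case $q=1$ of Theorem \ref{Lq} has the following consequence. The estimate
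(\ref{LW}) gives it only with $r^{n-2+\eps}$. For volume growth and total
scalar curvature of K\"ahler shrinkers, see \cite{Z}.

\begin{cor}
\label{gap} A complete gradient shrinking Ricci soliton either has Euclidean
volume growth or satisfies $Vol(B_{p}(r))\leq Cr^{n-2}$ for all $r\geq1$.
\end{cor}

These results follow from estimates for the Ricci flow generated by the
soliton, see Theorem \ref{flow}. For closed flows, sharp volume estimates for
the singular set and $L^{1}$ curvature bounds were proved by Fang and Li
(\cite{FL2}) in dimension four. Gianniotis and Leskas (\cite{GL}) proved
$L^{1}$ bounds under a Type I assumption, and Huang and Zhang (\cite{HZ})
proved $L^{2}$ bounds for bounded scalar curvature and $n\leq7$.

Our general plan is that of Jiang and Naber (\cite{JN}) and of Cheeger, Jiang
and Naber (\cite{CJN}). One decomposes the space into necks, measures a neck by
a splitting map, and argues by induction on the entropy. The difficulty is to
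prevent the splitting map from degenerating. In \cite{CJN,FL2} this rests on
sharp cone splitting, combined in \cite{FL2} with a \L ojasiewicz inequality.
We use instead linear inequalities on the two kinds of model flows, and sum
them over a stopping time family of cubes in the manner of David and Semmes
(\cite{DS}). The same summation gives the $L^{2}$ bound for the curvature.

The paper is arranged as follows. Section \ref{sec-heat} collects heat kernel
estimates, and Section \ref{sec-model} describes a flow which is close to a
model. The linear estimate is proved in Section \ref{sec-linear} and the
estimates for the flow in Section \ref{sec-neck}. In Section \ref{sec-integral}
we deduce the results stated above.

\section{The Ricci flow of a shrinking soliton}
\label{sec-heat}

Let $\varphi_{t}$ be generated by $\nabla f/|t|$, with $\varphi_{-1}=id$. Then
$g(t)=|t|\varphi_{t}^{*}g$, $t<0$, is a Ricci flow. From now on $x,y,z$ are
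points of spacetime, $t_{x}$ is the time of $x$, and $M_{t}=M\times\{t\}$. We
write $\square=\partial_{t}-\Delta$. The symbols $\iint$ and $|S|$ refer to the
measure $dV_{t}\,dt$. We freely rescale the flow and translate time.

Let $K(x,y)$, $t_{y}<t_{x}$, be the heat kernel, and let
$d\nu_{x,s}=K(x,\cdot)\,dV_{s}$ on $M_{s}$. The following facts are proved for
all shrinkers in \cite{LW1,LW2}; see in particular Theorems 1.2--1.5 and
Sections 2 and 3 of \cite{LW2}. For closed flows see \cite{B1}.

\begin{enumerate}
\item[(H1)] Each $\nu_{x,s}$ is a probability measure, and
$\int_{M_{t}}K(\cdot,y)\leq1$. A bounded solution of $\square u=0$ satisfies
$u(x)=\int u\,d\nu_{x,s}$ and
$\sup_{M_{t}}|\nabla u|\leq C(t-s)^{-1/2}\sup_{M_{s}}|u|$. If $|\nabla u|$ is
bounded and $s<s'<t_{x}$, then
\begin{equation*}
\int|\nabla u|^{2}d\nu_{x,s}-\int|\nabla u|^{2}d\nu_{x,s'}
=2\int_{s}^{s'}\!\!\int|\nabla^{2}u|^{2}d\nu_{x,t}\,dt.
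\end{equation*}

\item[(H2)] The Wasserstein distance $W_{1}(\nu_{x,s},\nu_{y,s})$ is
nondecreasing in $s$. For $\tau=t_{x}-s>0$ there is a point $z\in M_{s}$,
called a center of $\nu_{x,s}$, such that
$\int d_{s}^{2}(z,\cdot)\,d\nu_{x,s}\leq C\tau$ and
$K(x,y)\leq C\tau^{-n/2}e^{-d_{s}^{2}(z,y)/5\tau}$ on $M_{s}$.

\item[(H3)] A geodesic ball of radius $r$ in $M_{t}$ has volume at most $Cr^{n}$.

\item[(H4)] The Nash entropy
\begin{equation*}
\NN_{x}(\tau)=-\int\log K(x,\cdot)\,d\nu_{x,t_{x}-\tau}
-\tfrac n2\log(4\pi\tau)-\tfrac n2
\end{equation*}
is continuous, nonincreasing in $\tau$, at least $-A$, and tends to $0$ as
$\tau\to0$. There is $\eps_{0}=\eps_{0}(n)\in(0,\frac1{10})$ such that
$\NN_{x}(r^{2})\geq-\eps_{0}$ implies $|Rm|(x)\leq Cr^{-2}$.
\end{enumerate}

The cut-off functions of \cite[Section 2]{LW2} have uniformly bounded Laplacian
and time derivative on compact time intervals. Hence, if $v\geq0$ is integrable
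on $M\times[s,s']$ and $\square v\leq-F\leq0$, then
\begin{equation}
\int_{M_{s'}}v+\iint_{M\times[s,s']}(F+Rv)\leq\int_{M_{s}}v.  \label{mass}
\end{equation}

We use a spacetime distance of the kind introduced by Fang and Li (\cite{FL1}):
\begin{equation*}
d^{*}(x,y)=\inf\big\{r>|t_{x}-t_{y}|^{1/2}:\ W_{1}(\nu_{x,s},\nu_{y,s})\leq r
\text{ for }s=\max(t_{x},t_{y})-r^{2}\big\}.
\end{equation*}
By (H2), it satisfies the triangle inequality, $d^{*}\leq d_{t}$ on $M_{t}$,
and $d^{*}(x,z)\leq C\sqrt{\tau}$ for a center $z$ of $\nu_{x,t_{x}-\tau}$. Its
balls $B(x,r)$ are related to Bamler's parabolic balls by
$B(x,r)\subset P^{*}(x;r)\subset B(x,2r)$. So \cite[Theorem 1.4]{LW2} gives:

\begin{enumerate}
\item[(H5)] If $R\leq r^{-2}$ on
$B_{g(t_{x})}(x,r)\times[t_{x}-r^{2},t_{x}+r^{2}]$, then this set contains
$B(x,cr)$.
\end{enumerate}

We write $\|\cdot\|$ for the total variation norm of a measure.

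\begin{lem}
\label{basic} The following hold.
\begin{enumerate}
\item[(a)] $K(x,y)\leq C\tau^{-n/2}e^{-d^{*}(x,y)^{2}/10\tau}$, where
$\tau=t_{x}-t_{y}$.
\item[(b)] For $s<\min(t_{x},t_{y})$ we have
$\|\nu_{x,s}-\nu_{y,s}\|\leq Cd^{*}(x,y)(t_{x}-s)^{-1/2}$. If
$\|\nu_{x,s}-\nu_{y,s}\|\leq1$, then
$d^{*}(x,y)^{2}\leq C(\max(t_{x},t_{y})-s)$.
\item[(c)] $Vol(B(x,r)\cap M_{t})\leq Cr^{n}$ and
$cr^{n+2}\leq|B(x,r)|\leq Cr^{n+2}$. In particular, for $S\geq1$ the ball
$B(x,Sr)$ is covered by $CS^{n+2}$ balls of radius $r$.
\item[(d)] Let $u$ be a bounded solution of $\square u=0$ with
$|\nabla u|\leq1$ for $t\geq t_{x}-r^{2}$. Then $|u(x)-u(y)|\leq d^{*}(x,y)$
for $y\in B(x,r)$, and $\iint_{B(x,r)}|\nabla^{2}u|^{2}\leq Cr^{n}$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{basic}]
Part (a) follows from (H2). The first claim in (d) follows from (H1) and the
definition of $d^{*}$. Combined with the gradient estimate, it gives the first
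claim in (b). For the second, take balls about the two centers which carry
$\frac9{10}$ of the respective measures. These balls must intersect.

For $\tau\in[cr^{2},2cr^{2}]$, a geodesic ball of radius $C\sqrt{\tau}$ about a
center of $\nu_{x,t_{x}-\tau}$ lies in $B(x,r)$ and carries half of that
measure. By (a) its volume is at least $cr^{n}$. This is the lower bound in (c).

Now put $s=t_{x}-r^{2}$. Let $\phi$ solve the heat equation, starting at time
$s$ from a cut-off function of a ball of radius $Cr$ about a center of
$\nu_{x,s}$. Then $\phi\geq\frac12$ on $B(x,r)$ by (H2), and
$\int_{M_{t}}\phi\leq Cr^{n}$. This proves the upper bounds in (c). Finally,
$v=(|\nabla u|^{2}+8)\phi^{2}$ satisfies
$\square v\leq-|\nabla^{2}u|^{2}\phi^{2}$, so (\ref{mass}) completes the proof
of (d).
\end{proof}

Define the regularity scale by
\begin{equation*}
\rr(x)=\sup\{r>0:\ \NN_{x}(r^{2})\geq-\eps_{0}\}.
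\end{equation*}
By (H4) it is bounded below on compact sets, and $|Rm|\leq C\rr^{-2}$. Let
$\Sigma$ be the subset $\{|Rm|\geq2R\}$ of spacetime. If the soliton is
K\"ahler, we add to $\Sigma$ the set $\{|t|R\geq2\}$, where $t$ is the original
time parameter. The next three sections prove the following.

\begin{thm}
\label{flow} For every ball $B=B(x,r)$, every $\sigma>0$ and every time $t_{0}$,
\begin{equation*}
\sigma^{-4}\,|B\cap\{\rr\leq\sigma\}|+\int_{B\cap M_{t_{0}}}\rr^{-2}
+\iint_{B\cap\Sigma}|Rm|^{2}\leq Cr^{n-2}.
\end{equation*}
\end{thm}

We denote the three terms on the left by $m_{1}(B)$, $m_{2}(B)$, $m_{3}(B)$ and
regard $m_{1},m_{2},m_{3}$ as outer measures. Each scales like length to the
power $n-2$.

\section{Cylinders and cones}
\label{sec-model}

A \emph{model} is one of the following flows $\CC=N\times(-\infty,0)$.

\smallskip
\emph{Cylinders.} Here $N=\R^{k}\times\Sp^{2}$ or $\R^{k}\times\mathbb{RP}^{2}$,
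with $k=n-2$ and metric $dw^{2}+2|t|g_{\Sp^{2}}$. We put $\rho=\sqrt{|t|}$,
$E=\R^{k}$ and $\pi=w\in E$.

\emph{Cones.} Here $N=\R^{k}\times(\R^{4}\setminus\{0\})/\Gamma$ is flat, with
$k=n-4$ and coordinates $(w,\zeta)$. The group $\Gamma\subset O(4)$ acts freely
on $\Sp^{3}$, and $2\leq|\Gamma|\leq e^{A}$. We put $\rho=|\zeta|$,
$E=\R^{k}\times\R$ and $\pi=(w,t)\in E$. Distances in $E$ are measured by
$|(w,t)|=|w|+|t|^{1/2}$.
\smallskip

There are finitely many models. \emph{A condition written in square brackets is
imposed only in the case of a cone.}

Let $\overline{\CC}$ be obtained by adding the points with $\rho=0$ or $t=0$.
For a cylinder these form a copy of $\R^{k}$. Let $o$ be the point with $w=0$
and $\rho=t=0$. Each $q\in\overline{\CC}$ has explicit heat kernel measures
$\nu_{q,s}$, so $d^{*}$ and $\NN$ are defined on $\overline{\CC}$. This is a
complete metric space, it satisfies Lemma \ref{basic}(b), and
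\begin{equation}
\begin{gathered}
d^{*}(q,q')\geq c\big(|\pi(q)-\pi(q')|+|\rho(q)-\rho(q')|\big),\\
d^{*}(q,q')\leq C\big(|\pi(q)-\pi(q')|+\rho(q)+\rho(q')\big).
\end{gathered}
\label{modeldist}
\end{equation}
The entropy $\NN_{q}(\tau)$ tends to $0$ as $\tau/\rho(q)^{2}\to0$. As
$\rho(q)^{2}/\tau\to0$ it tends to $\log2-1$, $-1$ or $-\log|\Gamma|$, and each
of these is less than $-2\eps_{0}$.

We call $x$ a \emph{$\delta$-vertex at scale $r$} if the following holds after
normalizing $r=1$ and $t_{x}=0$. There are a model and an embedding $\psi$ into
$M$ of an open subset of $N$ containing
$N_{\delta}=\{|w|\leq\delta^{-1},\ [\delta\leq|\zeta|\leq\delta^{-1}]\}$ such
that, for $-\delta^{-1}\leq s\leq-\delta$, the metric $\psi^{*}g(s)$ is
$\delta$-close to the model metric in $C^{\lfloor1/\delta\rfloor}(N_{\delta})$,
and $\|\nu_{x,s}-\psi_{*}\nu_{o,s}\|<\delta$. We extend $\psi$ to spacetime by
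preserving time. The \emph{type} of the vertex is cylinder or cone.

We need two results of Bamler, from \cite{B2} and \cite[Section 2]{B3}. They
hold for rescaled flows of shrinkers with $\mu\geq-A$ by
\cite[Section 6]{LW2}.

\begin{enumerate}
\item[(B1)] Any sequence of such pointed flows has an $\mathbb{F}$-convergent
subsequence. The singular set of the limit has parabolic codimension at least
four. The metrics and the heat kernels of the base points converge smoothly on
the regular part, and the Nash entropies converge. If the limiting Nash entropy
is constant, the limit is a metric soliton, and so is invariant under parabolic
rescaling.

\item[(B2)] (\cite[Theorem 2.25]{B3}) Let $0<\gamma<\kappa$. The points of
$B(x,r)$ which are not $(n-2,\kappa,r')$-symmetric for any
$r'\in(\gamma r,\kappa r)$ are covered by $C(n,A,\kappa)\gamma^{3-n-\kappa}$
balls of radius $\gamma r$.
\end{enumerate}

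We use only one property of almost symmetric points. If $\kappa_{j}\to0$, any
limit of flows rescaled by $r_{j}'$ at $(n-2,\kappa_{j},r_{j}')$-symmetric
points is a metric soliton which splits off $\R^{n-2}$, or is a static Ricci
flat cone which splits off $\R^{n-4}$. By the codimension bound, the remaining
factor is a smooth two-dimensional shrinker or a Ricci flat cone over a smooth
three-manifold. So the limit is $\R^{n}$ or a model based at $o$; compare
\cite[Section 1]{FL2}.

\begin{prop}
\label{cover} Given $\delta,\eta>0$, there are $\beta,\gamma\in(0,1)$, depending
only on $n,A,\delta,\eta$, with the following property. The points
$y\in B(x,r)$ which satisfy
\begin{equation}
\NN_{y}(\beta r^{2})\leq-\eps_{0},\qquad
\NN_{y}(\beta r^{2})-\NN_{y}(r^{2}/\beta)\leq\beta  \label{pinch}
\end{equation}
and are not $\delta$-vertices at scale $r$ are covered by at most
$\eta\gamma^{2-n}$ balls of radius $\gamma r$.
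\end{prop}

\begin{proof}[Proof of Proposition \ref{cover}]
We claim that there is $\kappa<\frac12$, depending on $\delta$, such that the
following holds for each $\gamma$ once $\beta$ is small. If $y$ satisfies
(\ref{pinch}) and is $(n-2,\kappa,r')$-symmetric for some $r'\in(\gamma r,r)$,
then $y$ is a $\delta$-vertex at scale $r$.

Otherwise there are $\kappa_{j}\to0$ and $\gamma_{j}$ for which counterexamples
exist with arbitrarily small $\beta$. By (B1) we can take $\beta_{j}$ so small
that the $\mathbb{F}$-distance between the flows rescaled by $r$ and by $r'$
tends to zero on every compact time interval. Their common limit has entropy at
most $-\eps_{0}$, so it is a model. Smooth convergence shows that the points
are eventually $\delta$-vertices at scale $r$, a contradiction.

Now choose $\gamma<\kappa$ with $C(n,A,\kappa)\gamma^{1/2}\leq\eta$ and apply (B2).
\end{proof}

Let $x_{i}$ be $\delta_{i}$-vertices at scale $1$, in possibly different flows,
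with $\delta_{i}\to0$, $t_{x_{i}}=0$ and a common model. For
$q\in\overline{\CC}$ we write $y_{i}\to q$ if $t_{y_{i}}\to t_{q}$ and
$\|\nu_{y_{i},s}-\psi_{i*}\nu_{q,s}\|\to0$ for every $s<t_{q}$. In particular
$x_{i}\to o$.

\begin{lem}
\label{conv} In this situation the following hold.
\begin{enumerate}
\item[(a)] If $q_{i}\to q$ in $\CC$, then $\psi_{i}(q_{i})\to q$.
\item[(b)] Let $y_{i}\to q$ and $y_{i}'\to q'$. All limit points of
$d^{*}(y_{i},y_{i}')$ lie between $c\,d^{*}(q,q')$ and $Cd^{*}(q,q')$. All limit
points of $\rr(y_{i})$ lie between $c\rho(q)$ and $C\rho(q)$.
\item[(c)] If $d^{*}(x_{i},y_{i})$ is bounded $[$and $t_{y_{i}}\leq0]$, then
along a subsequence $y_{i}\to q$ for some $q\in\overline{\CC}$. If $q\in\CC$,
then eventually $y_{i}=\psi_{i}(q_{i})$ with $q_{i}\to q$.
\item[(d)] Let each $u_{i}$ be a bounded solution of the heat equation, with
$u_{i}(x_{i})=0$ and $|\nabla u_{i}|\leq C$ for $t\geq-T_{i}$, where
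$T_{i}\to\infty$. Along a subsequence, $u_{i}\circ\psi_{i}$ converges smoothly
on $\CC$ to $\langle a,w\rangle$ for some $a\in\R^{k}$. If $y_{i}\to q$ and
$s<t_{q}$, then $u_{i}(y_{i})\to\langle a,w(q)\rangle$ and
$\int|\nabla u_{i}|^{2}d\nu_{y_{i},s}\to|a|^{2}$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{conv}]
(a) The heat kernel dominates the Dirichlet kernel of $\psi_{i}(\Omega)$ for
every smooth domain $\Omega\Subset N$, and these kernels converge to the
Dirichlet kernel of $\Omega$ in the model. As $\Omega$ exhausts $N$, the latter
increase to the model kernel, because $\{\zeta=0\}$ has zero capacity. Both
$\nu_{\psi_{i}(q_{i}),s}$ and $\nu_{q,s}$ have mass one, so (a) follows.

(b) The first claim follows from Lemma \ref{basic}(b), applied in the flows and
in the model. For fixed $s$, the kernels $K_{i}=K(y_{i},\cdot)$ are uniformly
bounded on $M_{s}$, and so are the integrals $\int_{M_{s}}K_{i}^{1/2}$, by (H2)
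and (H3). Hence, for $S\subset M_{s}$, the integral
$\int_{S}|K_{i}\log K_{i}|$ is at most a fixed multiple of
$\int_{S}K_{i}^{3/4}\leq(\int_{S}K_{i})^{1/2}(\int K_{i}^{1/2})^{1/2}$. It
follows that $\NN_{y_{i}}(t_{y_{i}}-s)\to\NN_{q}(t_{q}-s)$. This gives the
second claim.

(c) We may assume $t_{y_{i}}\to t_{\infty}$. By Lemma \ref{basic}(b), choose
$s_{0}<\min(t_{\infty},0)-1$ with
$\|\nu_{y_{i},s_{0}}-\nu_{x_{i},s_{0}}\|\leq\frac14$. Take
$\chi\in C_{c}^{\infty}(N)$ with $0\leq\chi\leq1$ and
$\int\chi\,d\nu_{o,s_{0}}>\frac34$. Let $\phi_{i}$ and $\phi$ solve the heat
equation with data $\chi\circ\psi_{i}^{-1}$ and $\chi$ at time $s_{0}$. Then
$\phi_{i}(y_{i})\geq\frac12$ for large $i$, and
$\phi_{i}\circ\psi_{i}\to\phi$ by (a).

On the model, (\ref{mass}) is an equality for $\phi$. So (\ref{mass}) and
Fatou's lemma give $\limsup\int_{M_{s}}\phi_{i}\leq\int_{N}\phi\,dV_{s}$ for
$s_{0}<s<0$. For $s_{0}<s<\min(t_{\infty},0)$ and compact $\Omega\subset N$ we
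obtain
\begin{equation}
\tfrac12\leq\liminf\nu_{y_{i},s}(\psi_{i}(\Omega))
+C(t_{\infty}-s)^{-n/2}\int_{N\setminus\Omega}\phi\,dV_{s}.  \label{tight}
\end{equation}
On a cylinder $\int_{N}\phi\,dV_{s}\to0$ as $s\to0$. Taking $\Omega=\emptyset$
shows that $t_{\infty}\leq0$ in this case too.

Now let $s=t_{\infty}-4^{-j}$. For large $\Omega$, (\ref{tight}) gives
$\nu_{y_{i},s}(\psi_{i}(\Omega))\geq\frac14$ for large $i$. By (H2) there are
$q_{i}^{j}\in\Omega\times\{s\}$ with
$d^{*}(y_{i},\psi_{i}(q_{i}^{j}))\leq C2^{-j}$. Along a diagonal subsequence,
$q_{i}^{j}\to q^{j}$ for every $j$. By (a) and (b) the $q^{j}$ form a Cauchy
sequence. If $q$ is its limit, then $y_{i}\to q$ by Lemma \ref{basic}(b). If
$q\in\CC$, then $d^{*}(y_{i},\psi_{i}(q))\to0$, and (H5) gives the last claim.

(d) By Lemma \ref{basic}(d) and interior estimates, a subsequence converges to
a solution $u$ on $\CC$ with bounded gradient. On a cone, the derivatives of
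the lift of $u$ extend across $\{\zeta=0\}$ to bounded ancient solutions on
$\R^{n}$, so they are constant. As $\Gamma$ fixes no nonzero vector, $u$ is an
affine function of $w$.

On a cylinder the $w$-derivatives of $u$ are bounded ancient solutions, hence
constant. After subtracting a linear function of $w$ we have a solution on the
shrinking sphere. Its component of degree $l$ is a multiple of
$|t|^{l(l+1)/2}$, and the gradient bound excludes $l\geq1$. So $u$ is again
affine in $w$.

To see that $u_{i}(y_{i})\to u(q)$, approximate $q$ by points of $\CC$ and use
(b) and Lemma \ref{basic}(d). In particular $u(o)=0$. The last claim follows
from the gradient bound and the convergence of the measures.
\end{proof}

\section{A linear estimate}
\label{sec-linear}

For a $\delta$-vertex $x$ at scale $r$ and constants $L,L'\geq1$, $0<\eps<1$, set
\begin{align*}
D(x,r)&=\{y\in B(x,4Lr):\ \rr(y)\geq\eps r,\ [t_{y}\leq t_{x}-r^{2}]\},\\
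D'(x,r)&=\{y\in B(x,L'r):\ \rr(y)\geq\eps r/L',\ [t_{y}\leq t_{x}-r^{2}/4]\}.
\end{align*}

\begin{prop}
\label{linear} Given $L$, there are $L'\geq40L$ and $C_{0}$, depending only on
$n,A,L$, such that the following holds for every $\eps$ if
$\delta\leq\delta(n,A,L,\eps)$. Let $e=\rr^{-2}|\nabla^{2}u|^{2}$, where
$\square u=0$, or let $e=|Rm|^{2}$ and suppose that the model is a cone. Then
\begin{equation*}
\iint_{D(x,r)}e\leq C_{0}\iint_{D'(x,r)}\Big(\frac{\rr}{r}+\frac{\eps r}{\rr}\Big)e.
\end{equation*}
\end{prop}

It is essential that $C_{0}$ does not depend on $\eps$. On cylinders the proof
uses a commutator argument familiar from backward uniqueness (\cite{AN}). On
cones it uses the Bianchi identity to improve a borderline decay rate, an idea
which appears in \cite{BKN}.

\begin{proof}[Proof of Proposition \ref{linear}]
Let $\mathcal{H}$ be the Lichnerowicz heat operator, so that
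$\mathcal{H}(\nabla^{2}u)=0$. We first show that every compactly supported
symmetric two-tensor $X$ on a model $\CC$ satisfies
\begin{equation}
\iint\rho^{-2}|X|^{2}\leq4\iint\rho^{2}|\mathcal{H}X|^{2}.  \label{lin1}
\end{equation}
On a cone, Hardy's inequality in $\R^{4}$ gives
$\iint\rho^{-2}|X|^{2}\leq\iint|\nabla X|^{2}=\iint\langle X,\mathcal{H}X\rangle$,
and (\ref{lin1}) follows.

On a cylinder put $\tau=|t|$. In evolving orthonormal frames,
\begin{equation*}
\mathcal{H}=\partial_{t}-\Delta_{w}+\tau^{-1}\mathcal{L},\qquad
(\mathcal{L}X)_{ij}=-\Delta_{\Sp^{2}}X_{ij}-2R_{ikjl}X_{kl},
\end{equation*}
where $\mathcal{L}$ is computed at time $-1$. On functions times the metric of
the sphere, $\mathcal{L}$ has eigenvalues $\frac12l(l+1)-1$. On the orthogonal
complement it is nonnegative. So its spectrum lies in $\{-1\}\cup[0,\infty)$.

Write $X=\tau^{-1/2}Z$, $s=-\log\tau$ and
$\mathcal{A}=\frac12+\mathcal{L}-\tau\Delta_{w}$. With norms taken in
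$L^{2}(dV_{-1}\,ds)$, the left side of (\ref{lin1}) is $\|Z\|^{2}$, and
\begin{equation*}
\iint\rho^{2}|\mathcal{H}X|^{2}=\|(\partial_{s}+\mathcal{A})Z\|^{2}
=\|\partial_{s}Z\|^{2}+\|\mathcal{A}Z\|^{2}+\|\sqrt{\tau}\,\nabla_{w}Z\|^{2}.
\end{equation*}
Take the Fourier transform in $w$ and expand in eigentensors of $\mathcal{L}$.
For the eigenvalue $\lambda$, the last two terms have the multiplier
$(\frac12+\lambda+b)^{2}+b$, where $b=\tau|\xi|^{2}$. It equals
$b^{2}+\frac14$ if $\lambda=-1$, and is at least $\frac14$ if $\lambda\geq0$.
This proves (\ref{lin1}).

Next we show that every compactly supported $\Lambda^{2}$-valued two-form $X$
on a cone satisfies
\begin{equation}
\iint|X|^{2}\leq C\iint\big(\rho^{4}|\square X|^{2}+\rho^{2}|dX|^{2}\big).
\label{lin2}
\end{equation}
Lift $X$ to $\R^{k}\times(\R^{4}\setminus\{0\})$, and let $\nabla'$ denote the
spatial derivatives orthogonal to $\partial_{\rho}$. We have $\Delta\rho^{2}=8$
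and the radial Hardy inequality
$4\int|X|^{2}\leq\int\rho^{2}|\partial_{\rho}X|^{2}$. Therefore
\begin{equation}
\iint\rho^{2}|\nabla'X|^{2}\leq\iint\big(\rho^{2}|\nabla X|^{2}-4|X|^{2}\big)
=\iint\rho^{2}\langle X,\square X\rangle.  \label{lin3}
\end{equation}
Since $|\partial_{\rho}(d\rho\wedge X)|\leq|dX|+C|\nabla'X|$, the same Hardy
inequality gives
\begin{equation*}
\iint|d\rho\wedge X|^{2}\leq C\iint\rho^{2}\big(|dX|^{2}+|\nabla'X|^{2}\big).
\end{equation*}
A nonzero constant two-form cannot have zero wedge product with four
independent covectors. Together with the Poincar\'e inequality, this shows that
\begin{equation*}
\int|X|^{2}\leq C\int\big(|d\rho\wedge X|^{2}+\rho^{2}|\nabla'X|^{2}\big)
\end{equation*}
on each three-sphere on which $w,\rho,t$ are fixed. Combining the last two
inequalities with (\ref{lin3}) and the Cauchy--Schwarz inequality, we get
(\ref{lin2}).

Now normalize $r=1$ and $t_{x}=0$, and let constants depend on $L$. Consider
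the following subsets of $\CC$:
\begin{align*}
G&=\{|\pi|\leq a,\ \eps/a\leq\rho\leq a,\ [t\leq-1]\},\\
G'&=\{|\pi|<2a,\ \eps/2a<\rho<2a,\ [t<-\tfrac12]\}.
\end{align*}
By Lemma \ref{conv} and (\ref{modeldist}), we can choose $a$ and then $L'$,
independently of $\eps$, so that for small $\delta$
\begin{equation}
D(x,1)\subset\psi(G),\quad\psi(G')\subset D'(x,1),\quad
c\rho\leq\rr\circ\psi\leq C\rho\ \text{ on }G'.  \label{charts}
\end{equation}
Put $\vartheta=\rho+\eps/\rho$, which is at most $C$ on $G'$. There is a
cut-off function $\chi$, equal to $1$ on $G$, with
\begin{equation*}
\rho|\nabla\chi|+\rho^{2}\big(|\nabla^{2}\chi|+|\partial_{t}\chi|\big)\leq C\vartheta,
\end{equation*}
such that the parabolic ball of radius $c\rho$ about any point of its support
lies in $G'$.

Suppose that $\mathcal{H}X=0$ on $G'$ for the model metric. Apply (\ref{lin1})
to $\chi X$, and bound $\nabla X$ by interior estimates on these parabolic
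balls. We obtain
\begin{equation}
\iint_{G}\rho^{-2}|X|^{2}\leq C\iint_{G'}\vartheta\rho^{-2}|X|^{2}.  \label{loc1}
\end{equation}
In the same way, if $\square X=0$ and $dX=0$ on $G'$ in a cone, then
(\ref{lin2}) gives
\begin{equation}
\iint_{G}|X|^{2}\leq C\iint_{G'}\vartheta|X|^{2}.  \label{loc2}
\end{equation}

For fixed $\eps$ and small $\delta$, (\ref{loc1}) holds with $2C$ for
$X=\psi^{*}\nabla^{2}u$, and (\ref{loc2}) holds with $2C$ for $X=\psi^{*}Rm$.
Indeed, take counterexamples with $\delta_{i}\to0$ and multiply them by
constants so that the integral over $G'$ equals one. They solve linear
parabolic systems whose coefficients converge smoothly to those of the model.
For the curvature these are $\square X=Rm*X$, with the constraint
$d^{\nabla}X=0$, and $Rm\to0$. A subsequence converges smoothly on compact
subsets of $G'$, and the limit violates (\ref{loc1}) or (\ref{loc2}). In view
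of (\ref{charts}), this proves the Proposition.
\end{proof}

\section{Decomposition into necks}
\label{sec-neck}

Let $F(y,r)$ be the set of points of $B(y,r)$ which are not $\delta$-vertices
at scale $r$.

\begin{prop}
\label{neck} There are $c_{0},C_{*}$, depending only on $n,A$, such that for
every $\eta>0$ the following holds with some $\delta=\delta(n,A,\eta)$. If
$x_{0}$ is a $\delta$-vertex at scale $1$ and $\KK$ is a compact subset of
spacetime, then
\begin{equation*}
B(x_{0},c_{0})\cap\KK\subset\DD\cup\bigcup_{a}F(y_{a},r_{a})\cup\bigcup_{b}B(y_{b},r_{b}),
\end{equation*}
where all radii are at most $1$ and
\begin{equation*}
m_{1}(\DD)+m_{2}(\DD)+m_{3}(\DD)\leq C_{*},\qquad
\sum_{a}r_{a}^{n-2}\leq C_{*},\qquad\sum_{b}r_{b}^{n-2}\leq\eta.
\end{equation*}
\end{prop}

\begin{proof}[Proof of Proposition \ref{neck}]
Let $t_{x_{0}}=0$. We will choose constants $\Lambda,L,L',\eps,\theta$ in this
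order, all depending only on $n$ and $A$. The number $\delta$ is chosen last.
We write $\Psi$ for any quantity which tends to zero with $\delta$, uniformly
in the flow and in $\KK$.

\smallskip\emph{Step 1: a splitting map.} For $1\leq j\leq k$, let $u_{j}$ be
the bounded solution of the heat equation whose value at time $-T$ is
$\exp(1)\sqrt{T}\sin(w_{j}/\sqrt{T})$ times a cut-off function, transplanted by
$\psi$. By (H1), $|\nabla u_{j}|\leq C$ for $t\geq-T/2$. Put
\begin{equation*}
U=(u_{1},\dots,u_{k}),\qquad
Q(y,r)_{jl}=\int\langle\nabla u_{j},\nabla u_{l}\rangle\,d\nu_{y,t_{y}-r^{2}}.
\end{equation*}
If $T$ is fixed, $\delta\to0$ and the cut-off functions exhaust $N$, then
$u_{j}\circ\psi$ converges to $e^{-t/T}\sqrt{T}\sin(w_{j}/\sqrt{T})$ by Lemma
\ref{conv}(a). We may therefore let $T=T(\delta)\to\infty$ so slowly that
$|Q(x_{0},1)-Id|\leq\Psi$.

Subtract constants so that $U(x_{0})=0$. Define $\Phi=U$ for a cylinder and
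$\Phi=(U,t)$ for a cone. Then $\Phi$ is a $C$-Lipschitz map from
$B(x_{0},\sqrt{T}/10)$ to $E$. If $k=0$, all conditions on $Q$ below are vacuous.

Call $(x,r)$ a \emph{good pair} if $r\leq1$, $x\in B(x_{0},3L)$, $x$ is a
$\delta$-vertex at scale $r$ of the same type as $x_{0}$, and
$Q(x,r)\geq\frac14Id$. There is $\Lambda=\Lambda(n,A)\geq1$ with the following
property. Fix any $S$ and let $\delta$ be small. If $(x,r)$ is good and
$y,y'\in B(x,Sr)$ $[$with $t_{y},t_{y'}\leq t_{x}]$, then
\begin{equation}
\begin{gathered}
d^{*}(y,y')\leq\Lambda\big(|\Phi(y)-\Phi(y')|+\rr(y)+\rr(y')\big)+r,\\
\rr(y)\leq\Lambda\big(\rr(y')+d^{*}(y,y')\big)+r,\qquad\rr(x)\leq r.
\end{gathered}
\label{bilip}
\end{equation}
This follows by contradiction from Lemma \ref{conv} and (\ref{modeldist}).
Indeed, the rescaled maps $(U-U(x))/r$ subconverge to a linear map of $w$ whose
singular values are at least $\frac12$. We set $L=10n\Lambda$ and take
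$L',C_{0}$ from Proposition \ref{linear}.

Next let $x,y\in B(x_{0},3L)$ be $\Psi$-vertices at scales $r\leq1$ and
$r'\in[r/2,r]$, with $d^{*}(x,y)\leq2Lr$. They have the same type. Indeed, by
Lemma \ref{basic}(b) their heat kernel measures overlap at the time
$t_{x}-\tau$ with $\tau=Cr^{2}$, and there $\tau R$ is close to $1$ on a
cylinder and close to $0$ on a cone. Applying Lemma \ref{conv} at the later of
the two points, we also get
\begin{equation}
|Q(x,r)-Q(y,r')|\leq\Psi,\quad\text{and}\quad
|t_{x}-t_{y}|\leq\Psi r^{2}\ \text{ for cylinders}.  \label{adj}
\end{equation}

\smallskip\emph{Step 2: a tree of cubes.} Tile $E$ by translates of the
half-open unit cube $I_{0}$ centered at $0$, and subdivide dyadically. For a
cone, a cube $I$ of side $\ell_{I}$ has length $\ell_{I}^{2}$ in the time
direction. In both cases $I$ has measure $\ell_{I}^{n-2}$ and diameter at most
$n\ell_{I}$. Choose $c_{0}<1$ so that $\Phi(B(x_{0},c_{0}))\subset I_{0}$.

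We define a family $\TT$ of cubes $I$ with marked points $x_{I}$, starting from
$I_{0}$ and $x_{0}$. Let $J$ be a child of $I\in\TT$. A \emph{candidate} for
$J$ is a $\delta$-vertex $y\in\KK$ at scale $\ell_{J}$ with $\Phi(y)\in J$ and
$d^{*}(y,x_{I})\leq L\ell_{I}$. If some candidate has
$Q(y,\ell_{J})\geq\frac12Id$, we put $J$ in $\TT$ and let $x_{J}$ be such a
candidate. Otherwise $J$ is \emph{stopped}. A stopped cube which has a
candidate is called \emph{degenerate}, and we let $x_{J}$ be any of its
candidates.

The family $\TT$ is finite, because $\rr$ is bounded below on $\KK$. The
stopped cubes are disjoint subsets of $I_{0}$. Marked points satisfy
\begin{equation}
d^{*}(x_{J},x_{I})\leq2L\ell_{I}\quad\text{for }J\subset I.  \label{anc}
\end{equation}
By (\ref{adj}), $(y,\ell_{J})$ is a good pair for every candidate $y$ for $J$.
Since $\Phi$ is Lipschitz and $\Phi(x_{I})\in I$, any set $W$ of diameter at
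most $Sr$ satisfies
\begin{equation}
\#\{I\in\TT:\ \ell_{I}=r,\ x_{I}\in W\}\leq C(1+S)^{n-2}.  \label{count}
\end{equation}
Conversely, fix $S$ and let $\delta$ be small. If $I,I'\in\TT$ have side $r$, then
\begin{equation}
\mathrm{dist}(I,I')\leq Sr\quad\Longrightarrow\quad
d^{*}(x_{I},x_{I'})\leq(\Lambda S+L)r.  \label{branch}
\end{equation}
This is proved by induction on the generation. The statement for the parents
gives $d^{*}(x_{I},x_{I'})\leq(2\Lambda S+6L)r$. So (\ref{bilip}) applies at
the later of the two points, and improves the bound to $\Lambda(S+2n+2)r+r$.

Let $\theta$ be a small power of $\frac14$. Call $I\in\TT$ \emph{interior} if
every dyadic cube of side $\theta\ell_{I}$ within distance $\ell_{I}/\theta$ of
$I$ belongs to $\TT$. This forces $\ell_{I}\leq\theta$. Let $\partial\TT$ be
the set of the remaining cubes of $\TT$. We claim that
\begin{equation}
\sum_{I\in\partial\TT}\ell_{I}^{n-2}\leq C(n,\theta).  \label{carleson}
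\end{equation}
Let $O_{r}$ be the $(2nr/\theta)$-neighborhood of the union of the cubes of
$\TT$ of side $r$. These sets shrink as $r$ decreases. If $I\in\partial\TT$ has
side $r$, there is a cube $J\notin\TT$ of side $\theta r$ within distance
$r/\theta$ of $I$. No subcube of $J$ is in $\TT$, so a fixed proportion of $J$
lies in $O_{r}\setminus O_{\theta^{3}r}$. Each $J$ arises from at most
$C(n,\theta)$ cubes $I$. Hence the sum in (\ref{carleson}) is at most
$C(n,\theta)\sum_{r}(|O_{r}|-|O_{\theta^{3}r}|)$, which telescopes.

\smallskip\emph{Step 3: interior cubes.} Write $D_{I}=D(x_{I},\ell_{I})$ and
$D_{I}'=D'(x_{I},\ell_{I})$. Let $\DD$ and $\DD'$ be the unions of these sets
over $I\in\TT$.

Let $I$ be interior, $r=\ell_{I}$ and $y\in B(x_{I},L'r)$. Let $\ell$ be dyadic
with $\max(\theta r,\rr(y))\leq\ell\leq\theta^{-1/2}r$. We claim that there is
$I'\in\TT$ of side $\ell$ with
\begin{equation}
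d^{*}(y,x_{I'})\leq3L\ell,\qquad[t_{y}\leq t_{x_{I'}}-\ell^{2}].  \label{star}
\end{equation}
Let $J$ be the cube of side $\theta r$ which contains $\Phi(y)$ for a cylinder,
and $\Phi(y)+(0,3\ell^{2})$ for a cone. If $\theta$ is small, then $J\in\TT$.
Apply (\ref{branch}) to $J$ and a subcube of $I$. With (\ref{anc}), this bounds
$d^{*}(y,x_{J})/\ell_{J}$ by a constant independent of $\delta$. For a cone we
also have $t_{x_{J}}\geq t_{y}+2\ell^{2}$. Thus (\ref{bilip}) applies at
$(x_{J},\ell_{J})$ and gives $d^{*}(y,x_{J})\leq L\ell$. The ancestor $I'$ of
$J$ of side $\ell$ satisfies (\ref{star}), by (\ref{anc}) and because
$\Phi(x_{I'})\in I'$.

For a cone, the choice $y=x_{I}$, $\ell=\theta^{-1/2}r$ produces a point $x_{J}$
which is later than all of $B(x_{I},L'r)$. So in both cases, if $I$ is
interior, then (\ref{bilip}) holds for all $y,y'\in B(x_{I},L'r)$, with no
restriction on their times. In particular $\rr\leq Cr$ on this ball.

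If $\theta$ is small in terms of $\eps$, it follows that for interior $I$
\begin{equation}
y\in B(x_{I},L'\ell_{I}),\ \ \rr(y)\geq\frac{\eps\ell_{I}}{L'}
\quad\Longrightarrow\quad
\#\{I'\in\TT:\ y\in D_{I'}\}\geq\log_{2}\frac1\eps-1.  \label{mult}
\end{equation}
Indeed, (\ref{star}) applies to every dyadic $\ell\in[\rr(y),\rr(y)/\eps]$.

\smallskip\emph{Step 4: summing the linear estimate.} Let
$e=\rr^{-2}|\nabla^{2}U|^{2}$, or let $e=|Rm|^{2}$ in the case of a cone. We
claim that
\begin{equation}
\iint_{\DD'}e\leq\Psi.  \label{energy}
\end{equation}
On $D_{I}'$ we have $\eps\ell_{I}/L'\leq\rr\leq C\ell_{I}$. By (\ref{count}), a
point lies in at most $C$ sets $D_{I}'$ with $I$ of a given side. Summing two
geometric series, we get
\begin{equation*}
\sum_{I\in\TT}\Big(\frac{\rr}{\ell_{I}}+\frac{\eps\ell_{I}}{\rr}\Big)1_{D_{I}'}\leq C.
\end{equation*}
So Proposition \ref{linear} gives
$\sum_{I}\iint_{D_{I}}e\leq C_{1}\iint_{\DD'}e$, where $C_{1}\geq1$ is
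independent of $\eps$ and $\theta$. We now fix $\eps$ so that
$\log_{2}\frac1\eps-1\geq2C_{1}$, and then we fix $\theta$.

By (\ref{mult}), the union of the sets $D_{I}'$ over interior $I$ carries at
most half of the finite integral $\iint_{\DD'}e$. Therefore
\begin{equation*}
\iint_{\DD'}e\leq2\sum_{I\in\partial\TT}\iint_{D_{I}'}e.
\end{equation*}
By Lemma \ref{conv}(b)--(d), $\iint_{D_{I}'}e\leq\Psi\ell_{I}^{n-2}$. So
(\ref{energy}) follows from (\ref{carleson}).

\smallskip\emph{Step 5: degenerate cubes.} We prove that
\begin{equation}
\sum_{J\text{ degenerate}}\ell_{J}^{n-2}\leq\Psi.  \label{deg}
\end{equation}
If $J$ is degenerate, then $x_{J}$ is a $\Psi$-vertex at every dyadic scale
$r\in[\ell_{J},1]$. To see this, let $\kappa$ be dyadic and tend to zero
sufficiently slowly with $\delta$. By (\ref{anc}), $x_{J}$ lies within
$2L\kappa r$ of a $\delta$-vertex at a scale in $[\kappa r,r]$. The assertion
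then follows from Lemma \ref{basic}(b) and the scale invariance of the models.

Hence $Q(x_{J},1)\geq\frac34Id$ by (\ref{adj}), and by Lemma \ref{conv}(d)
\begin{equation*}
h(x_{J},r):=\mathrm{tr}\,Q(x_{J},r)-\mathrm{tr}\,Q(x_{J},r/2)\leq\Psi.
\end{equation*}
The matrix $Q(x_{J},r)$ is nondecreasing in $r$ by (H1), and it has an
eigenvalue below $\frac12$ at $r=\ell_{J}$. So the sum of $h(x_{J},\ell_{I})$
over the ancestors $I\in\TT$ of $J$ is at least $\frac14$. For $I\in\TT$, let
$h_{I}$ be the maximum of $h(x_{J},\ell_{I})$ over degenerate $J\subset I$, or
zero if there are none. Degenerate cubes are disjoint, so
\begin{equation}
\sum_{J\text{ degenerate}}\ell_{J}^{n-2}\leq4\sum_{I\in\TT}\ell_{I}^{n-2}h_{I}.
\label{cheb}
\end{equation}
By (H1), Lemma \ref{basic}(a) and (\ref{anc}),
\begin{equation}
h_{I}\leq C\ell_{I}^{-n}\iint_{\{t\geq-5L^{2}\}}G_{I}|\nabla^{2}U|^{2},\qquad
G_{I}=\exp\Big(-\frac{d^{*}(x_{I},\cdot)^{2}}{20\ell_{I}^{2}}\Big).  \label{hI}
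\end{equation}

To split this integral, define
\begin{equation*}
\dd(z)=\min_{I\in\TT}\big(\ell_{I}+d^{*}(z,x_{I})\big),\qquad
W_{P}=\{z\in B(x_{P},4L\ell_{P}):\ \dd(z)>\ell_{P}/2\}
\end{equation*}
for $P\in\TT$. The sets $W_{P}$ cover $\{\dd\leq1\}$: given $z$, take the
ancestor $P$ of a minimizing cube with $\dd(z)\leq\ell_{P}<2\dd(z)$.

If $P$ is interior, then $\rr\geq\ell_{P}/40L$ on $W_{P}$. Otherwise
(\ref{star}), with $\ell\in(\ell_{P}/40L,\ell_{P}/20L]$, would give a point of
$W_{P}$ with $\dd\leq\ell_{P}/5$. So for interior $P$ we have
$W_{P}\subset\DD$ by (\ref{mult}), and $\rr\leq C\ell_{P}$ on $W_{P}$ by Step 3.

Put $\alpha=1-\frac1n$. For any $I,P\in\TT$, the distance from $x_{I}$ to
$W_{P}$ is at least $\ell_{P}/2-\ell_{I}$. Together with (\ref{count}), this gives
\begin{equation}
\sum_{\ell_{I}=r}\ \sup_{W_{P}}G_{I}^{\alpha}\leq C\min\{1,(r/\ell_{P})^{3}\}.
\label{gauss}
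\end{equation}
Let $a_{I}$, $b_{I,P}$ and $b_{I,\infty}$ be the contributions to the right
side of (\ref{hI}) from the union of the $W_{P}$ with $P$ interior, from
$W_{P}$ with $P\in\partial\TT$, and from $\{\dd>1\}$, respectively.

By (\ref{gauss}), $\sum_{I}\ell_{I}^{-2}G_{I}\leq C\ell_{P}^{-2}\leq C\rr^{-2}$
on $W_{P}$ for interior $P$. Hence $\sum_{I}\ell_{I}^{n-2}a_{I}\leq\Psi$ by
(\ref{energy}). By Lemma \ref{basic}(d),
$b_{I,P}\leq C(\ell_{P}/\ell_{I})^{n}\sup_{W_{P}}G_{I}$. Therefore
\begin{equation*}
\sum_{I}\ell_{I}^{n-2}b_{I,P}^{\alpha}
\leq C\ell_{P}^{n-2}\sum_{r\text{ dyadic}}\frac{\ell_{P}}{r}\min\{1,(r/\ell_{P})^{3}\}
\leq C\ell_{P}^{n-2}.
\end{equation*}
On $\{\dd>1\}$ we have $d^{*}(x_{I},\cdot)>1-\ell_{I}$. Covering by unit balls
and using Lemma \ref{basic}(c),(d), we find $b_{I,\infty}\leq C\ell_{I}^{n}$.
So $\sum_{I}\ell_{I}^{n-2}b_{I,\infty}^{\alpha}\leq C$.

Finally, $h_{I}\leq\Psi$ and $\min(\Psi,b)\leq\Psi^{1/n}b^{\alpha}$. Hence, with
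a new $\Psi$,
\begin{equation*}
h_{I}\leq a_{I}+\Psi\Big(b_{I,\infty}^{\alpha}+\sum_{P\in\partial\TT}b_{I,P}^{\alpha}\Big).
\end{equation*}
Inserting this in (\ref{cheb}) and using (\ref{carleson}), we obtain (\ref{deg}).

\smallskip\emph{Step 6: the covering.} Let $y\in B(x_{0},c_{0})\cap\KK$. Take
the smallest $I\in\TT$ with $\Phi(y)\in I$ and $d^{*}(y,x_{I})\leq L\ell_{I}$,
and let $J$ be the child of $I$ which contains $\Phi(y)$. The points $y$
leading to a given $J$ are covered by $C$ balls of radius $\ell_{J}$.

If $J$ is degenerate, we count these balls among the $B(y_{b},r_{b})$. By
(\ref{deg}), $\sum r_{b}^{n-2}\leq\eta$ for small $\delta$.

If $J$ is stopped but not degenerate, then $y$ is not a $\delta$-vertex at
scale $\ell_{J}$, since $J$ has no candidate.

If $J\in\TT$, then $L\ell_{J}<d^{*}(y,x_{J})\leq4L\ell_{J}$. By the choice of
$L$, whenever (\ref{bilip}) applies to $y$ and $x_{J}$ with $r=\ell_{J}$, it
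gives $\rr(y)>\ell_{J}$. If $J$ is interior, it does apply, and $y\in\DD$ by
(\ref{mult}). If $J\in\partial\TT$, then $y$ is not a $\delta$-vertex at scale
$\ell_{J}$. For otherwise $y$ would be a candidate, with $\rr(y)\leq\ell_{J}$,
and (\ref{bilip}) would apply at the later of $y$ and $x_{J}$.

Thus the remaining points are covered by sets $F(y_{a},r_{a})$ coming from
stopped cubes and from $\partial\TT$. We have $\sum r_{a}^{n-2}\leq C$ by the
disjointness of the stopped cubes and by (\ref{carleson}).

\smallskip\emph{Step 7: the measure of $\DD$.} The set $D_{I}$ meets
$\{\rr\leq\sigma\}$ only if $\ell_{I}\leq\sigma/\eps$. There are at most
$r^{2-n}$ cubes of side $r$ in $\TT$. Hence
$m_{1}(\DD)\leq C\sigma^{-4}\sum_{r\leq\sigma/\eps}r^{4}\leq C$, where the sum
is over dyadic $r$.

Next, $m_{2}(D_{I})\leq C\ell_{I}^{n-2}$ by Lemma \ref{basic}(c). For a cone,
$D_{I}$ meets $M_{t_{0}}$ for at most $Cr^{4-n}$ cubes of side $r$. So
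$m_{2}(\DD)\leq C\sum_{r\leq1}r^{2}\leq C$. For a cylinder, (\ref{charts}) gives
$c\ell_{I}^{2}\leq t_{x_{I}}-t\leq C\ell_{I}^{2}$ on $D_{I}$. Also, (\ref{adj})
gives $|t_{x_{I}}-t_{x_{I'}}|\leq\Psi\ell_{I}^{2}$ for $I'\subset I$. If both
$D_{I}$ and $D_{I'}$ meet $M_{t_{0}}$, it follows that
$\ell_{I'}\geq c\ell_{I}$. So the cubes concerned have bounded overlap in
$I_{0}$, and again $m_{2}(\DD)\leq C$.

For a cone, $m_{3}(\DD)\leq\Psi$ by (\ref{energy}). For a cylinder we show that
$\DD\cap\Sigma=\emptyset$. By (\ref{charts}), $|Rm|\leq(1+\Psi)R$ and $R>0$ on
$\DD$. Suppose in addition that the soliton is K\"ahler, and let $S$ be the
immersed two-sphere through $y\in D_{I}$ given by $\psi$. As $\delta\to0$, the
complex structures subconverge to one which commutes with the Ricci tensor of
the cylinder, and so preserves the tangent planes of the spheres. Hence the
integral of the Ricci form over $S$ has absolute value at least $4\pi-\Psi$. In
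the original time parameter, the Ricci form is cohomologous to the K\"ahler
form divided by $2|t|$. Therefore
\begin{equation*}
4\pi-\Psi\leq\frac{Area(S)}{2|t|}\leq(1+\Psi)\frac{4\pi}{|t|R(y)},
\end{equation*}
so $|t|R(y)<2$. This proves the Proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flow}]
Let $m$ be the restriction of $m_{1}+m_{2}+m_{3}$ to a compact set $\KK$. By
Lemma \ref{basic}(c), the $\delta$-vertices at scale $r$ in a ball $B(x,r)$ are
covered by at most $C_{2}=C_{2}(n,A)$ balls of radius $c_{0}r$ centered at such
vertices. Put $\eta=1/(4C_{2})$ and take $\delta$ from Proposition \ref{neck}.
Then take $\beta,\gamma$ from Proposition \ref{cover}, applied with $\delta$
and $\eta'=\eta/(1+C_{*})$. Define
\begin{equation*}
Y_{a}(x,r)=\{y\in B(x,r):\ \NN_{y}(r^{2}/\beta)\geq-a\},\qquad
\Theta(a)=\sup_{x,r}\,r^{2-n}m(Y_{a}(x,r)).
\end{equation*}
The densities of the three measures are bounded on $\KK$, so $\Theta(a)$ is
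finite by Lemma \ref{basic}(c). On $Y_{\eps_{0}}(x,r)$ we have $\rr\geq r$, and
hence $\Theta(\eps_{0})\leq C$.

Let $a>\eps_{0}$, $a'=\max(a-\beta,\eps_{0})$ and $Y=Y_{a}(x,r)$. For $s\leq r$,
monotonicity gives $Y\cap B(z,s)\subset Y_{a}(z,s)$. Consider the points of
$Y\cap B(z,s)$ with $\NN_{y}(\beta s^{2})\geq-a'$. Covering them by balls of
radius $\beta s$, we see that their measure is at most $C\Theta(a')s^{n-2}$.
The other points satisfy (\ref{pinch}) at scale $s$. So Proposition \ref{cover}
yields
\begin{equation*}
m(Y\cap F(z,s))\leq\Xi s^{n-2},\qquad\Xi=\eta'\Theta(a)+C\Theta(a').
\end{equation*}
Apply this to $F(x,r)$, and apply Proposition \ref{neck}, rescaled, to each of
the $C_{2}$ balls. We obtain
\begin{equation*}
r^{2-n}m(Y)\leq\Xi+C_{2}\big(C_{*}+C_{*}\Xi+\eta\Theta(a)\big)
\leq\tfrac12\Theta(a)+C\big(1+\Theta(a')\big).
\end{equation*}
Thus $\Theta(a)\leq C(1+\Theta(a'))$. After at most $1+A/\beta$ steps we get
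$\Theta(A)\leq C$. Since $Y_{A}(x,r)=B(x,r)$ and $C$ is independent of $\KK$,
the Theorem is proved.
\end{proof}

\section{Curvature and volume of shrinking solitons}
\label{sec-integral}

We return to the original time parameter. By \cite[Theorem 1.3(i)]{LW2},
\begin{equation*}
K((p,t),(y,-2))\leq Ce^{-c\,d_{-2}(p,y)^{2}}\quad\text{for }-1\leq t\leq-\tfrac14.
\end{equation*}
With (H3), this gives $d^{*}((p,-1),(p,t))\leq C$ for these $t$. The point $p$
is fixed by $\varphi_{t}$. So rescaling and summing a geometric series gives
the same bound for all $t\in[-1,0)$. Therefore
\begin{equation*}
\mathcal{P}=\{(y,t):\ -1\leq t<0,\ d_{t}(p,y)<1\}
\end{equation*}
lies in a $d^{*}$-ball of radius $C$. Theorem \ref{flow} now gives, for all
$\lambda>0$ and all $t$,
\begin{equation}
|\mathcal{P}\cap\{|Rm|\geq\lambda\}|\leq\frac{C}{\lambda^{2}},\qquad
\int_{\mathcal{P}\cap M_{t}}|Rm|\leq C,\qquad
\iint_{\mathcal{P}\cap\Sigma}|Rm|^{2}\leq C.  \label{P}
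\end{equation}
The slice of $\mathcal{P}$ at time $t=-s^{-2}$ is isometric to
$(B_{p}(s),s^{-2}g)$. The isometry carries $\Sigma$ to its slice
$\Sigma_{-1}\subset M$ at time $-1$.

\begin{proof}[Proof of Theorem \ref{Lq}]
The second inequality in (\ref{P}), at $t=-r^{-2}$, reads
\begin{equation}
\int_{B_{p}(r)}|Rm|\leq Cr^{n-2}.  \label{L1}
\end{equation}
Let $V(\lambda)=Vol(B_{p}(r)\cap\{|Rm|\geq\lambda\})$. Apply the first
inequality in (\ref{P}) with $\lambda r^{2}$ in place of $\lambda$, keeping
only the slices with $r\leq s\leq2r$. We get
$r^{-n-2}V(\lambda)\leq C\lambda^{-2}r^{-4}$, which is the weak type estimate.
Finally,
\begin{equation*}
\int_{B_{p}(r)}|Rm|^{q}\leq\int_{B_{p}(r)}|Rm|
+q\int_{1}^{\infty}\lambda^{q-1}V(\lambda)\,d\lambda\leq\frac{C}{2-q}\,r^{n-2}.
\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{L2}]
In the variable $s$, the third inequality in (\ref{P}) becomes
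\begin{equation*}
\int_{1}^{\infty}s^{1-n}\int_{B_{p}(s)\cap\Sigma_{-1}}|Rm|^{2}\,ds\leq C.
\end{equation*}
By Fubini's theorem, $\int_{\Sigma_{-1}}|Rm|^{2}(1+f)^{1-n/2}\leq C$. This
proves the first claim, and shows that $\Sigma_{-1}$ contributes at most
$Cr^{n-2}$ to $\int_{B_{p}(r)}|Rm|^{2}$.

On $B_{p}(r)\setminus\Sigma_{-1}$ we have $|Rm|\leq b$, where
$b=2+2\sup_{B_{p}(r)}R$ in general and $b=4$ in the K\"ahler case. By Theorem
\ref{Lq},
\begin{equation*}
\int_{B_{p}(r)\setminus\Sigma_{-1}}|Rm|^{2}\leq\int_{B_{p}(r)}|Rm|
+2\int_{1}^{b}\lambda V(\lambda)\,d\lambda\leq Cr^{n-2}\log b.
\end{equation*}
This gives (\ref{single}) and the K\"ahler estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal{P}_{r}=\mathcal{P}\cap\{t\leq-(2r)^{-2}\}$. Since $R\leq f$ on
the soliton, we have $|Rm|\leq2R\leq Cr^{4}$ on
$\mathcal{P}_{r}\setminus\Sigma$. By (\ref{P}), each set
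$\{2^{j}\leq|Rm|<2^{j+1}\}$ contributes at most $C$ to
$\iint_{\mathcal{P}_{r}}|Rm|^{2}$. The same holds for $\Sigma$, and for
$\{|Rm|<1\}$ because $|\mathcal{P}|\leq C$. Only $C\log r$ values of $j$ are
needed, so
\begin{equation*}
2\int_{1}^{2r}s^{1-n}\int_{B_{p}(s)}|Rm|^{2}\,ds
=\iint_{\mathcal{P}_{r}}|Rm|^{2}\leq C\log r.
\end{equation*}
At a point at distance $d\leq r$ from $p$ we have
$\int_{\max(1,d)}^{2r}s^{1-n}ds\geq c(1+f)^{1-n/2}$. The first claim follows
by Fubini's theorem.

In particular, $\int_{\{f\leq s\}}|Rm|^{2}(1+f)^{1-n/2}\leq C\log(2+s)$ for all
$s\geq0$. The superlevel sets of a nonincreasing function $\omega$ are
intervals starting at $0$. Integrating over them gives
\begin{equation*}
\int_{M}|Rm|^{2}(1+f)^{1-\frac n2}\omega(f)
\leq C\omega(0)+C\int_{0}^{\infty}\frac{\omega(s)}{2+s}\,ds.
\end{equation*}
Conversely, on $\Sp^{2}\times\R^{n-2}$ the norms $|Rm|$ and $|Ric|$ are positive
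constants and $f=1+|w|^{2}/4$. There the integral is finite only if
$\int_{1}^{\infty}\omega(s)\frac{ds}{s}<\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gap}]
We use a weighted form of the volume identity of Cao and Zhou (\cite{CZ}). For
$0<\lambda\leq1$ put $Z(\lambda)=\lambda^{n/2}\int_{M}e^{-\lambda f}$.
Integration by parts gives
$\int_{M}(\Delta f-\lambda|\nabla f|^{2})e^{-\lambda f}=0$. Since
$\Delta f=\frac n2-R$ and $|\nabla f|^{2}=f-R$, we find
\begin{equation*}
Z'(\lambda)=(1-\lambda)\lambda^{\frac n2-1}\int_{M}Re^{-\lambda f}.
\end{equation*}
By (\ref{L1}), $0\leq Z'\leq C$. Let $Z_{0}=\lim_{\lambda\to0}Z(\lambda)$.

If $Z_{0}=0$, then $Vol(B_{p}(r))\leq Cr^{n}Z(r^{-2})\leq Cr^{n-2}$ for
$r\geq1$. If $Z_{0}>0$, then by (H3) there is $a$, independent of $r\geq1$,
such that the complement of $B_{p}(ar)$ contributes at most $Z_{0}/2$ to
$Z(r^{-2})$. Hence $Vol(B_{p}(ar))\geq Z_{0}r^{n}/2$, and the volume growth is
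Euclidean.
\end{proof}

\end{document}
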